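# Smith theory for finite simple groups of large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an alternating or classical group of degree $m$ has a mod $p$ acyclic fixed set on every mod $p$ acyclic complex of dimension at most $c_p\sqrt m$. The complex need not be finite, and $p$ need not be the defining characteristic. When $m$ is a power of $p$ we obtain a linear range for the alternating group, which is optimal up to a constant. This determines the families of finite simple groups that act without fixed points on contractible, or mod $p$ acyclic, complexes of bounded dimension.

## 1. Introduction

The basic tool for finding fixed points of a finite group on a contractible space is Smith's theorem. If a finite $p$-group acts on a finite-dimensional mod $p$ acyclic complex, then the fixed set is mod $p$ acyclic, and in particular nonempty.

Every finite group $G$ not of prime power order acts without a fixed point on some finite-dimensional contractible complex (see [CF, FR, O], or Proposition 5.4 below). One can therefore ask for the least dimension $d(G)$ of such a complex. We write $d_p(G)\le d(G)$ for the least dimension of a mod $p$ acyclic $G$-complex without a fixed point. Complexes are not assumed to be finite.

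In dimension two, building on work of Aschbacher and Segev [AS, S], Oliver and Segev [OS] determined the finite simple groups that act without a fixed point on a $\mathbb Z$-acyclic complex. They are $PSL_2(2^k)$, $PSL_2(q)$ with $q\equiv\pm3 \pmod 8$, and $Sz(2^k)$, all of Lie rank one. The analysis uses the fact that solvable groups have acyclic fixed sets in such complexes, which fails in higher dimensions. This leaves the problem of whether, in every dimension, only simple groups of bounded rank can occur.

For groups of Lie type in characteristic $p$ there is a familiar argument. For instance, $SL_m(p^k)$ is generated by $m$ root subgroups, any $m-1$ of which generate a $p$-group. The theorems of Smith and Helly then give a fixed point in dimensions up to $m-2$; see [ABJLMS, F] for this method. Generating sets of the same kind exist in alternating groups of certain special degrees, exponential in the number of generators [CK]. To our knowledge the problem has remained open for alternating groups in general, and for classical groups acting on mod $p$ acyclic complexes when $p$ is not the characteristic.

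In this paper we settle these cases. The *degree* of $A_m$ is $m$, and the degree of a finite classical group is the dimension of its natural module.

**Theorem 1.1** (Theorem 5.3). *Let $p$ be a prime and $n\ge1$. Let $G$ be an alternating group or a finite simple classical group, in any characteristic, of degree*
$$m\ \ge\ 12pn\,(2n+p+9).$$
*If $X$ is a mod $p$ acyclic $G$-CW complex of dimension at most $n$, then $X^G$ is mod $p$ acyclic.*

Combining this with a construction of actions and the classification of finite simple groups, we obtain the following answer.

**Theorem 1.2** (Theorem 5.5). *For a family of non-abelian finite simple groups and a prime $p$, the following are equivalent.*

1. *The function $d$ is bounded on the family.*
2. *The function $d_p$ is bounded on the family.*
3. *The alternating and classical groups in the family have bounded degree.*

For suitable degrees we find the exact order of growth.

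**Theorem 1.3** (Corollary 5.2 and Theorem 5.5). *If $m\ge 8$ is a power of $2$, then $m/96\le d_2(A_m)\le d(A_m)\le 2m+1$.*

For general $m$ our results place $d(A_m)$ between a multiple of $\sqrt m$ and $2m+1$. We do not determine its order of growth in general.

**Remark 1.4.** The proof of Theorem 1.1 does not use that $G$ is finite, and it applies unchanged to the special automorphism group $\mathrm{SAut}(F_m)$ of a free group. Earlier fixed point theorems for this group assume that the space is CAT(0) [V] or a homology manifold [BV].

The proof stratifies $X$ by isotropy. We twist the chain complex of $X$ so that it stays acyclic, while the cells with small stabilizers are pushed into negative degrees. As a result, every cycle in $X^G$ already bounds in the union $Y$ of the strata with large stabilizers. An elementary abelian $p$-subgroup with large orbits has the same fixed points in $Y$ as $G$, so the localization theorem finishes the argument when $m$ is divisible by a large power of $p$. A version of Helly's theorem then gives the remaining degrees. The idea of exploiting many commuting conjugates appears in Bridson's duplication criterion for CAT(0) spaces [Bri], where convexity of fixed sets is available.

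### 1.1. Overview

Section 2 records the forms of the localization theorem and of Helly's theorem that we need. Section 3 constructs the twisted chain complex and proves a general fixed point criterion. Section 4 collects generation properties of alternating and classical groups. Section 5 deduces Theorem 1.1, first for divisible degrees and then for all degrees, and ends with the construction of actions without fixed points.

## 2. Preliminaries on acyclic $G$-complexes

### 2.1. Smith groups

We fix a prime $p$ and an integer $n\ge1$, and put $N=n+2$. Chains and cochains have coefficients in $\mathbb F_p$ unless otherwise stated. A *$G$-complex* is a $G$-CW complex, and $G_\sigma$ is the stabilizer of a cell $\sigma$.

We write $\widetilde C(X)$ for the augmented cellular chain complex. Its generator in degree $-1$ is regarded as a cell that is fixed by $G$ and belongs to every subcomplex. We call $X$ *acyclic* if $\widetilde C(X)$ is exact, so the empty complex is not acyclic.

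**Definition 2.1.** A discrete group $G$ is *$n$-Smith* if $X^G$ is acyclic for every acyclic $G$-complex $X$ of dimension at most $n$.

Finite $p$-groups are $n$-Smith for all $n$ [Bro, §VII.10]. The class of $n$-Smith groups is closed under quotients and extensions.

### 2.2. Localization

**Lemma 2.2.** *Let $P$ be a finite elementary abelian $p$-group and $Y$ a finite-dimensional $P$-complex. Suppose that the inclusion $\widetilde C(Y^P)\to\widetilde C(Y)$ factors through a complex $T$ of $\mathbb F_pP$-modules with $H_j(T)=0$ for all $j\ge-1$. Then $Y^P$ is acyclic.*

*Proof.* Choose a quasi-isomorphism $F\to\widetilde C(Y^P)$, where $F$ is a complex of free $\mathbb F_pP$-modules in degrees $\ge-1$. Since $T$ is exact in these degrees, the composite $F\to T$ is null-homotopic. Hence the restriction map in reduced Borel cohomology
$$\widetilde H^*_P(Y)\longrightarrow\widetilde H^*_P(Y^P)=H^*(P)\otimes\widetilde H^*(Y^P)$$
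is zero. Here $\widetilde H^*_P(-)$ means $\mathrm{Ext}^*_{\mathbb F_pP}(\widetilde C(-),\mathbb F_p)$.

Let $u\in H^*(P)$ be the product of the Bocksteins of the nonzero elements of $H^1(P)$. It is not a zero divisor, and it restricts to zero on every proper subgroup. By the skeletal filtration, a power of $u$ annihilates $H^*_P(Y,Y^P)$. Since the restriction map is zero, this module contains $H^*(P)\otimes\widetilde H^*(Y^P)$ with a degree shift. Therefore $\widetilde H^*(Y^P)=0$. ∎

### 2.3. A Helly theorem

The next lemma is a variant of the Helly argument in [ABJLMS, F]. It allows $K_A$ to be larger than the group generated by the $K_{\{j\}}$ with $j\in A$.

**Lemma 2.3.** *Suppose that an $n$-Smith subgroup $K_A\le G$ is given for each proper subset $A\subsetneq\{1,\dots,N\}$, and that $K_A\le K_{A'}$ whenever $A\subseteq A'$. If $K_{\{1\}},\dots,K_{\{N\}}$ generate $G$, then $G$ is $n$-Smith.*

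*Proof.* Let $X$ be an acyclic $G$-complex of dimension at most $n$. Put $X_A=\bigcap_{j\in A}X^{K_{\{j\}}}$, with $X_\emptyset=X$. The intersection over all $j$ is $X^G$.

Let $M$ be the total complex of the $\widetilde C(X_A)$ for proper $A$. The summand for $A$ is shifted down by $N-1-|A|$, and the maps between summands are the inclusions $X_A\subseteq X_{A\setminus\{j\}}$, with simplicial signs. Define $M'$ in the same way from the complexes $X^{K_A}\subseteq X_A$. The signed inclusions into the summands with $|A|=N-1$ give chain maps
$$\widetilde C(X^G)\longrightarrow M'\longrightarrow M.$$
The complex $M'$ is exact, because each $X^{K_A}$ is acyclic.

The cone of the composite is the total complex taken over all subsets $A$. Filter it by the dimension of the cells of $X$. A cell $\sigma$ contributes the augmented chain complex of the simplex on $\{j: K_{\{j\}}\le G_\sigma\}$. This is exact unless that set is empty, in which case it is one generator in degree $\dim\sigma-(N-1)\le-1$.

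So the cone has no homology in degrees $\ge0$, and $\widetilde H_j(X^G)\to H_j(M)$ is injective for all $j\ge-1$. This map factors through $H_j(M')=0$. ∎

## 3. Groups generated along a graph

In this section we prove the fixed point criterion on which the paper rests. It concerns groups generated by subgroups most pairs of which commute.

**Definition 3.1.** A *graph of generators* for $G$ consists of a finite simple graph $\Gamma$, a subgroup $G_e\le G$ for each edge $e$, and a finite elementary abelian $p$-subgroup $P\le G$ acting on $\Gamma$, such that:

1. each $G_e$ is generated by finitely many elements of order $p$;
2. $G_e$ and $G_{e'}$ commute elementwise when $e$ and $e'$ are disjoint;
3. $gG_eg^{-1}=G_{ge}$ for $g\in P$;
4. $G$ is generated by $P$ and the $G_e$.

A subgroup $H\le G$ *misses* the edge $e$ if $G_e\not\le H$. We call $H$ *small* if it misses $2n+1$ pairwise disjoint edges.

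### 3.1. The chamber

**Construction 3.2.** Choose finite generating sets $S_e\subset G_e$ consisting of elements of order $p$. After adding conjugates, we may assume that $gS_eg^{-1}=S_{ge}$ for $g\in P$. Let $S$ be the disjoint union of the $S_e$, so that each element of $S$ belongs to a specified edge.

Let $\Delta$ be the flag complex on $S$ whose simplices are the sets of elements belonging to pairwise disjoint edges. Let $Z\subseteq[0,1]^S$ be the set of points whose support is empty or a simplex of $\Delta$. This is the Davis chamber of $\Delta$ [D]. It is a finite contractible cubical complex, and $P$ acts on it fixing the origin.

For a cube $\kappa$ of $Z$, let $A_\kappa\le G$ be generated by those $s\in S$ whose coordinate is identically $1$ on $\kappa$. These elements commute, so $A_\kappa$ is a finite $p$-group. For $H\le G$ put
$$Z_H=\{z\in Z:\ z_s=1\text{ for some }s\in S\text{ not lying in }H\}.$$
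The relative cochain complex $C^*(Z,Z_H)$ is spanned by the duals $\kappa^*$ of the cubes with $A_\kappa\le H$.

The following is a case of the connectivity estimates for matching complexes of Aharoni–Haxell [AH] and Meshulam [M]. We include the short proof.

**Lemma 3.3.** *If $H$ is small, then $H^i(Z,Z_H)=0$ for $i\le n$.*

*Proof.* For nonempty $\beta\subseteq S$, the set of $z\in Z$ with $z_s=1$ for all $s\in\beta$ is empty unless $\beta$ is a simplex. In that case it is star-shaped about the indicator function of $\beta$. By the nerve lemma, $Z_H$ is homotopy equivalent to the full subcomplex $\Delta_H\subseteq\Delta$ on the elements not in $H$. We must therefore show that $\widetilde H_i(\Delta_H)=0$ for $i\le n-1$.

Since $H$ is small, $\Delta_H$ has a simplex $\mu$ with $2n+1$ vertices. Let $\tau$ be a simplex of $\Delta_H$ with at most $n$ vertices. The edges of $\Gamma$ that occur in $\tau$ have at most $2n$ endpoints, so some edge occurring in $\mu$ is disjoint from all of them. The corresponding vertex of $\mu$ is a cone point of the full subcomplex on $\tau\cup\mu$.

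These contractible subcomplexes increase with $\tau$. They carry both the inclusion of the $(n-1)$-skeleton of $\Delta_H$ and the constant map to a vertex of $\mu$. The inclusion is therefore null-homotopic, which proves the claim. ∎

### 3.2. The fixed point criterion

**Theorem 3.4.** *Suppose that $G$ has a graph of generators in which every $P$-orbit of edges contains $2n+1$ pairwise disjoint edges. Then $G$ is $n$-Smith.*

*Proof.* Let $X$ be an acyclic $G$-complex of dimension at most $n$, and let $Y$ be the set of points whose stabilizer is not small. Subgroups of small subgroups are small, so $Y$ is a subcomplex. It is $P$-invariant and contains $X^G$.

If $x$ is fixed by $P$, then the set of edges missed by $G_x$ is $P$-invariant. By hypothesis, either this set is empty or $G_x$ is small. Hence
$$Y^P=X^G. \tag{1}$$

For a subcomplex $X'\subseteq X$, let
$$T(X')\subseteq\widetilde C(X')\otimes C^*(Z)$$
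be spanned by the elements $\sigma\otimes\kappa^*$ with $A_\kappa\le G_\sigma$, placed in degree $\dim\sigma-\dim\kappa$. This is a subcomplex. Indeed, passing to the boundary of $\sigma$ can only enlarge $G_\sigma$, and passing to the coboundary of $\kappa^*$ can only shrink $A_\kappa$. We filter it in two ways.

First filter $T(X)$ by $\dim\kappa$. The layers are direct sums of shifted copies of the complexes $\widetilde C(X^{A_\kappa})$, which are exact by Smith's theorem. So $T(X)$ is exact.

Next filter $T(X)/T(Y)$ by $\dim\sigma$. The layers are direct sums of the complexes $\sigma\otimes C^*(Z,Z_{G_\sigma})$ with $G_\sigma$ small. By Lemma 3.3 their homology lies in degrees at most $\dim\sigma-(n+1)\le-1$. It follows that
$$H_j(T(Y))\cong H_{j+1}\big(T(X)/T(Y)\big)=0\qquad\text{for } j\ge-1. \tag{2}$$

The group $P$ acts diagonally on $T(Y)$. There are $P$-equivariant chain maps
$$\widetilde C(X^G)\longrightarrow T(Y)\longrightarrow\widetilde C(Y).$$
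The first sends $\sigma$ to $\sigma\otimes1$, where $1\in C^0(Z)$ is the constant cocycle. The second evaluates cochains at the origin of $Z$. Their composite is the inclusion. By (1), (2) and Lemma 2.2, $X^G$ is acyclic. ∎

**Example 3.5.** Let $p=2$ and $P=(\mathbb Z/2)^a$. The complete graph on $P$, with a transposition on each edge, is a graph of generators for the symmetric group on $P$. The orbits of edges are perfect matchings, so this group is $n$-Smith when $2^a\ge4n+2$.

Similarly, a disjoint union of $2^a$ edges shows that the solvable group $S_3\wr P$ is $n$-Smith when $2^a>2n$.

## 4. Alternating and classical groups

In this section we set up notation that treats all the groups in Theorem 1.1 and Remark 1.4 together. A *structure* $V$ is an object of one of the following kinds:

- **(a)** a finite set;
- **(b)** a finite-dimensional vector space over a fixed finite field;
- **(c)** such a space with a nondegenerate alternating, Hermitian or quadratic form, where a quadratic form is called nondegenerate if its polar form is;
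- **(d)** a finitely generated free group.

Its *degree* is its cardinality, dimension or rank. We write $\oplus$ for disjoint union, direct sum, orthogonal sum or free product, and $kV$ for the sum of $k$ copies of $V$.

Let $G(V)$ be the commutator subgroup of $\mathrm{Aut}(V)$. In the degrees that concern us, this is $\mathrm{Alt}(V)$, $SL(V)$, $Sp(V)$, $SU(V)$, $\Omega(V)$ or $\mathrm{SAut}(V)$. Every simple classical group is a quotient of some $G(V)$. A decomposition $V=U\oplus U'$ embeds $G(U)$ in $G(V)$, acting trivially on $U'$.

Let $E$ be the two-point set, the plane, the hyperbolic plane or the free group of rank two, according to the case. We call $V$ *large* if it has $(p+4)E$ as a summand. In cases (a)–(c) the group $G(V)$ is then quasisimple. We refer to [T] for this and the other standard facts about classical groups used below.

**Lemma 4.1.** *Let $q\ge1$. Every structure has the form $U\oplus tqE$, where $U$ has degree at most $2q$ and $U\oplus U'\cong2qE$ for some $U'$.*

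*Proof.* Every structure is the sum of a multiple of $E$ and a structure of degree at most $2$. In case (c) this is the Witt decomposition. Dividing the number of copies of $E$ by $q$ gives $t$ and $U$.

In case (c), the sum of $U$ and the same space with the negative form is hyperbolic of dimension at most $4q$, so $U'$ exists. In the other cases its existence is clear. ∎

**Lemma 4.2.**

1. *If $V$ is large, then $G(V)$ is generated by finitely many elements of order $p$.*
2. *If $V=A\oplus C\oplus B$ with $C$ large, then $G(A\oplus C)$ and $G(C\oplus B)$ generate $G(V)$.*

*Proof.* We begin with case (d). The group $\mathrm{SAut}(F_m)$ is generated by the Nielsen automorphisms $\rho_{ij}:x_i\mapsto x_ix_j$ and $\lambda_{ij}:x_i\mapsto x_jx_i$ [G]. For distinct $i,j,k$, the element $\rho_{ik}$ is a commutator of $\rho_{ij}^{\pm1}$ and $\rho_{jk}^{\pm1}$, and likewise for $\lambda_{ik}$. So the Nielsen automorphisms involving one fixed basis element of $C$ generate, which proves (2).

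In the quotient by the normal closure of the even permutations of the basis, all the $\rho_{ij}$ become equal, hence trivial. The same holds for the $\lambda_{ij}$. So conjugates of $A_m$ generate. Since $A_m$ is generated by elements of order $p$ and $\mathrm{SAut}(F_m)$ is finitely generated, (1) follows.

In cases (a)–(c), the quasisimple group $G(V)$ contains $A_{p+4}$, permuting copies of $E$. It therefore contains a noncentral element of order $p$, whose conjugates generate. This proves (1).

For (2) in case (a), use the $3$-cycles through two fixed points of $C$. In case (b), use the elementary matrices in the row and column of one basis vector of $C$.

In case (c), choose a hyperbolic pair $e,f$ in $C$. For a nondegenerate subspace $U\supseteq C$, let $R_e(U)\le G(U)$ be the unipotent radical of the stabilizer of $\langle e\rangle$. It consists of the isometries of $U$ that fix $e$ and act trivially on $(U\cap e^\perp)/\langle e\rangle$. The map $g\mapsto g(f)-f$ is a homomorphism from $R_e(U)$ onto this quotient space, and its kernel consists of isometries supported on $\langle e,f\rangle$.

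Hence $R_e(A\oplus C)$ and $R_e(C\oplus B)$ generate $R_e(V)$, and the same holds for $f$. Finally, $R_e(V)$ and $R_f(V)$ are the unipotent radicals of opposite parabolic subgroups. They generate a noncentral normal subgroup, which must be $G(V)$. ∎

## 5. The fixed point theorem

We now prove the main results. We apply Theorem 3.4 to structures divisible by a power of $p$, use Lemma 2.3 to remove the divisibility, and then construct the actions that give the upper bounds.

### 5.1. Divisible degrees

**Theorem 5.1.** *Let $q>6n$ be a power of $p$, and let $V$ be the sum of $q$ copies of a large structure. Then $G(V)$ is $n$-Smith.*

*Proof.* Index the copies $V_x$ by the elements $x$ of an elementary abelian group $P$ of order $q$. Since $q\ge7$, translations are even permutations of $P$, and $\mathrm{Alt}(P)$ is perfect. Permuting the copies therefore embeds $P$ in $G(V)$.

Let $\Gamma$ be the complete graph on $P$, and put $G_{\{x,y\}}=G(V_x\oplus V_y)$. By Lemma 4.2, applied repeatedly, this is a graph of generators for $G(V)$.

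An orbit of edges has the form $\{\{x,x+v\}:x\in P\}$ with $v\ne0$. Each coset of $\langle v\rangle$ contains $\lfloor p/2\rfloor\ge p/3$ pairwise disjoint edges of this orbit. So the orbit contains at least $q/3>2n$ pairwise disjoint edges, and Theorem 3.4 applies. ∎

**Corollary 5.2.** *If $m\ge8$ is a power of $2$, then $d_2(A_m)\ge m/96$.*

*Proof.* This is trivial for $m\le64$. Otherwise a set of $m$ points is the sum of $q=m/16$ copies of $8E$. By Theorem 5.1 with $p=2$, the group $A_m$ is $n$-Smith whenever $1\le n<m/96$. ∎

### 5.2. All degrees

**Theorem 5.3.** *If $V$ has degree $m\ge12pn(2n+p+9)$, then $G(V)$ and all its quotients are $n$-Smith.*

*Proof.* Let $q$ be the least power of $p$ greater than $6n$, so that $q\le6pn$. Write $V=U\oplus tqE$ and choose $U'$ as in Lemma 4.1. Then $2tq\ge m-2q\ge 2q(2n+p+8)$, that is,
$$t-2N\ \ge\ p+4.$$
Since $U\oplus U'\cong 2qE$, we can decompose
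$$V=W\oplus R_1\oplus\dots\oplus R_N,\qquad W=U\oplus(t-2N)qE,\qquad R_j=U_j\oplus U_j',$$
with $U_j\cong U$ and $U_j'\cong U'$.

For a proper subset $A\subsetneq\{1,\dots,N\}$, let $i(A)$ be the least index not in $A$, and put
$$V_A=W\oplus U'_{i(A)}\oplus\bigoplus_{j\in A}R_j,\qquad K_A=G(V_A).$$
We regard $K_A$ as a subgroup of $G(V)$ acting trivially on the remaining summands, and check the hypotheses of Lemma 2.3.

If $A\subseteq A'$, then either $i(A)\in A'$ or $i(A)=i(A')$. In both cases $K_A\le K_{A'}$.

Combining $U'_{i(A)}$ with the copy of $U$ in $W$ gives
$$V_A\cong(t-2N+2+2|A|)\,qE.$$
This is the sum of $q$ copies of a large structure, so $K_A$ is $n$-Smith by Theorem 5.1.

Finally, $K_{\{j\}}$ contains $G(W\oplus R_j)$. Since $W$ is large, these subgroups generate $G(V)$ by Lemma 4.2. ∎

### 5.3. Actions without fixed points

The upper bound comes from the usual construction by induction over isotropy types, as in [O, OS, LN]. We give the argument in order to keep track of the dimension.

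For a prime $\ell$ and an $\ell$-subgroup $Q$ of a finite group, let $\mathcal S_{>Q}$ be the poset of $\ell$-subgroups properly containing $Q$.

**Proposition 5.4.** *Let $G$ be a finite group and $s\ge3$. Suppose that $H_s(\mathcal S_{>Q};\mathbb F_\ell)=0$ for every prime $\ell$ and every nontrivial $\ell$-subgroup $Q$. Then $G$ acts on a contractible complex of dimension at most $s+1$ with stabilizers of prime power order.*

*Proof.* We use the following observation twice.

$(*)$ *Suppose a finite group $L$ acts on a finite-dimensional complex $Y$, and its nontrivial $\ell$-subgroups have mod $\ell$ acyclic fixed sets. If $\widetilde H_*(Y;\mathbb F_\ell)$ is concentrated in one degree, then it is a projective $\mathbb F_\ell L$-module.*

It suffices to check this over a Sylow $\ell$-subgroup $D$, which we may assume is nontrivial. The singular set of $D$ is mod $\ell$ acyclic by Mayer–Vietoris. So the module is the only homology of a bounded complex of free $\mathbb F_\ell D$-modules. These modules are also injective, so the complex splits, and $(*)$ follows.

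For each $\ell$ we first build a $G$-complex $X_\ell$ of dimension at most $s$. Its stabilizers will be nontrivial $\ell$-groups, and every nontrivial $\ell$-subgroup will have a mod $\ell$ acyclic fixed set. We start with the empty complex and treat the conjugacy classes of these subgroups $Q$ in order of decreasing size.

Let $X$ be the complex built before treating $Q$. Then $X^Q$ is the union of the mod $\ell$ acyclic complexes $X^{Q'}$ with $Q'\in\mathcal S_{>Q}$. For each point of $X^Q$ there is a largest $Q'$ fixing it. Hence $X^Q$ is equivalent to the homotopy colimit of the $X^{Q'}$, and has the mod $\ell$ homology of $\mathcal S_{>Q}$. In particular $H_s(X^Q;\mathbb F_\ell)=0$.

Put $L=N_G(Q)/Q$. Attach free $L$-cells of dimension at most $s-1$ to make $X^Q$ $(s-2)$-connected. Its reduced mod $\ell$ homology is now concentrated in degree $s-1$, and is projective by $(*)$. By the Eilenberg swindle, it becomes free after we attach infinitely many free orbits of $(s-1)$-cells trivially.

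By the Hurewicz theorem a basis is represented by spheres. Attaching free orbits of $s$-cells along them makes $X^Q$ mod $\ell$ acyclic. We attach the corresponding cells of type $G/Q$ to $X$, which does not change the fixed sets treated earlier. This completes the construction of $X_\ell$.

Now attach free $G$-cells to $\coprod_\ell X_\ell$ to obtain an $(s-1)$-connected complex $Y$ of dimension at most $s$. The module $H_s(Y;\mathbb Z)$ is free abelian, and its reduction mod every prime is projective by $(*)$. It is therefore cohomologically trivial, and hence projective over $\mathbb ZG$ by Rim's theorem [Bro, §VI.8]. Make it free by attaching free orbits of $s$-cells trivially, and attach free orbits of $(s+1)$-cells along a basis. The result is contractible. ∎

**Theorem 5.5.** *A simple alternating or classical group $G$ of degree $m$ has $d(G)\le2m+1$, and $d$ is bounded on the remaining non-abelian finite simple groups. Consequently the three conditions in Theorem 1.2 are equivalent.*

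*Proof.* By [Q, Propositions 2.1 and 6.1], $\mathcal S_{>Q}$ is homotopy equivalent to a complex of dimension less than the $\ell$-rank of $N_G(Q)/Q$. For $G=A_m$ this rank is less than $m$, since the $\ell$-part of $m!$ is less than $\ell^m$.

Suppose $G$ is classical and $\ell$ is not the characteristic. Over the algebraic closure, a finite $\ell$-subgroup of $GL_m$ is monomial. It is thus an extension of a subgroup of $S_m$ by a diagonal group, so its elementary abelian sections have rank less than $2m$.

Suppose instead that $\ell$ is the characteristic. If $N_G(Q)/Q$ has a nontrivial normal $\ell$-subgroup, then $\mathcal S_{>Q}$ is contractible [Q, Proposition 2.4]. Otherwise $Q$ is the unipotent radical of a parabolic subgroup [BT]. In that case $\mathcal S_{>Q}$ is equivalent to the building of the Levi quotient [Q, Theorem 3.1], whose dimension is less than the Lie rank of $G$.

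So Proposition 5.4 applies with $s=2m$. The resulting action has no fixed point, because $G$ does not have prime power order.

The exceptional groups of Lie type have Lie rank at most $8$ and are sections of $GL_{248}$ in their own characteristic, so the same argument applies with $s=496$. By the classification of finite simple groups, only finitely many groups remain, and Proposition 5.4 applies to each of them for some $s$.

This proves that (3) implies (1) in Theorem 1.2. Condition (1) implies (2) because $d_p\le d$, and (2) implies (3) by Theorem 5.3. ∎

## References

[ABJLMS] G. Arzhantseva, M. R. Bridson, T. Januszkiewicz, I. J. Leary, A. Minasyan and J. Świątkowski, *Infinite groups with fixed point properties*, Geom. Topol. 13 (2009), 1229–1263.

[AH] R. Aharoni and P. Haxell, *Hall's theorem for hypergraphs*, J. Graph Theory 35 (2000), 83–88.

[AS] M. Aschbacher and Y. Segev, *A fixed point theorem for groups acting on finite 2-dimensional acyclic simplicial complexes*, Proc. London Math. Soc. 67 (1993), 329–354.

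[Bri] M. R. Bridson, *On the dimension of CAT(0) spaces where mapping class groups act*, J. Reine Angew. Math. 673 (2012), 55–68.

[Bro] K. S. Brown, *Cohomology of Groups*, Springer, 1982.

[BT] A. Borel and J. Tits, *Éléments unipotents et sous-groupes paraboliques de groupes réductifs I*, Invent. Math. 12 (1971), 95–104.

[BV] M. R. Bridson and K. Vogtmann, *Actions of automorphism groups of free groups on homology spheres and acyclic manifolds*, Comment. Math. Helv. 86 (2011), 73–90.

[CF] P. E. Conner and E. E. Floyd, *On the construction of periodic maps without fixed points*, Proc. Amer. Math. Soc. 10 (1959), 354–360.

[CK] P.-E. Caprace and M. Kassabov, *Tame automorphism groups with property (T) and alternating quotients*, Trans. Amer. Math. Soc. 376 (2023).

[D] M. W. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton University Press, 2008.

[F] B. Farb, *Group actions and Helly's theorem*, Adv. Math. 222 (2009), 1574–1588.

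[FR] E. E. Floyd and R. W. Richardson, *An action of a finite group on an $n$-cell without stationary points*, Bull. Amer. Math. Soc. 65 (1959), 73–76.

[G] S. M. Gersten, *A presentation for the special automorphism group of a free group*, J. Pure Appl. Algebra 33 (1984), 269–279.

[LN] I. J. Leary and B. E. A. Nucinkis, *On groups acting on contractible spaces with stabilizers of prime power order*, arXiv:0903.1189.

[M] R. Meshulam, *The clique complex and hypergraph matching*, Combinatorica 21 (2001), 89–94.

[O] R. Oliver, *Fixed-point sets of group actions on finite acyclic complexes*, Comment. Math. Helv. 50 (1975), 155–177.

[OS] B. Oliver and Y. Segev, *Fixed point free actions on $\mathbb Z$-acyclic 2-complexes*, Acta Math. 189 (2002), 203–285.

[Q] D. Quillen, *Homotopy properties of the poset of nontrivial $p$-subgroups of a group*, Adv. Math. 28 (1978), 101–128.

[S] Y. Segev, *Group actions on finite acyclic simplicial complexes*, Israel J. Math. 82 (1993).

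[T] D. E. Taylor, *The Geometry of the Classical Groups*, Heldermann, 1992.

[V] O. Varghese, *Fixed points for actions of $\mathrm{Aut}(F_n)$ on CAT(0) spaces*, Münster J. Math. 7 (2014).
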